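\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\d{{\rm d}}
\def\cA{\mathcal A}
\def\sW{\mathsf W}
\def\sR{\mathsf R}
\def\sA{\mathsf A}

\begin{document}

\title{A reaction--diffusion attractor that no smooth ODE can reproduce}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using Pesin theory and Yomdin's reparametrisation method, we show that on every smooth bounded domain of dimension at least three there is a dissipative reaction--diffusion system, with $C^\infty$ nonlinearity, whose global attractor is not topologically equivalent to any attractor of any $C^\infty$ ordinary differential equation, in any finite dimension. The change of variables may be an arbitrary homeomorphism and time may be reparametrised. The smoothness threshold is sharp: on the three-sphere the same construction gives an attractor that is the global attractor of a $C^r$ equation for every finite $r$.
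\end{abstract}

\maketitle

\section{Introduction}

We consider dissipative parabolic equations
\begin{equation}\label{pde}
\frac{\d u}{\d t}=\mathcal G(u),\qquad u\in H,
\end{equation}
on a Hilbert space $H$, whose semigroup $S(t)$ has a global attractor $\cA$, that is, a compact invariant set attracting all bounded sets. Typically $\cA$ has finite dimension, and one would like to conclude that its dynamics is that of an ordinary differential equation
\begin{equation}\label{ode}
\frac{\d y}{\d t}=\mathcal F(y),\qquad y\in\R^M .
\end{equation}
The problem was posed by Eden et al.\ (1994). In the form given to it by Pinto de Moura, Robinson and S\'anchez-Gabites (2011), it asks for an equation \eqref{ode} and a map $L$ such that
\begin{itemize}
\item[(i)] $L$ is a homeomorphism of $\cA$ onto a subset of $\R^M$,
\item[(ii)] $L$ takes solutions on $\cA$ to solutions of \eqref{ode}, and
\item[(iii)] $L\cA$ is the global attractor of \eqref{ode}.
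\end{itemize}

Assuming that $\mathcal G$ is Lipschitz on $\cA$ and that $\cA-\cA$ has finite Assouad dimension, those authors obtained (i) and (ii) with a log-Lipschitz $\mathcal F$, and (iii) up to an arbitrarily small error. They left the exact statement open. Robinson and S\'anchez-Gabites (2016) proved a counterpart for homeomorphisms that needs only finite topological dimension. All three properties hold when \eqref{pde} has an inertial manifold (Foias et al., 1988). The resulting $\mathcal F$ is in general little better than $C^1$ (Chow et al., 1992). However, Kostianko and Zelik (2024) showed that for smooth equations with arbitrarily large spectral gaps one can make $\mathcal F$ of class $C^r$, for any finite $r$, by increasing $M$.

In the other direction, there are equations without inertial manifolds of various kinds, and attractors without bi-Lipschitz or even log-Lipschitz projections (Mallet-Paret et al., 1993; Romanov, 2000; Eden et al., 2013; Kostianko and Zelik, 2018). These examples restrict the regularity of $L$. They rest on spectra of equilibria, on rates of convergence or on metric properties of $\cA$, none of which survives a merely continuous change of variables. So they leave open the possibility that a smooth parabolic equation has only the dynamics of a smooth ODE, seen in bad coordinates. The underlying question (see Robinson, 1999) is whether the dynamics on $\cA$ can be more complicated than any that occurs on an attractor in finite dimensions. We show that in the smooth category it can, even if (i)--(iii) are weakened as follows.

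\begin{definition}
A compact invariant set $X$ of a flow or a diffeomorphism is \emph{stable} if every neighbourhood $U$ of $X$ contains a neighbourhood of $X$ whose forward orbit stays in $U$. Flows $S$ on $\cA$ and $\varphi$ on $X$ are \emph{topologically equivalent} if there is a homeomorphism $h_0:\cA\to X$ and, for each $u\in\cA$, an increasing homeomorphism $\tau_u$ of $\R$ such that $h_0(S(t)u)=\varphi(\tau_u(t))h_0(u)$.
\end{definition}

\noindent Global and local attractors are stable. Our main result is the following.

\begin{theorem}\label{main}
Let $\Omega$ be a compact connected smooth Riemannian manifold of dimension $d\ge3$, possibly with boundary; for example a torus, or the closure of a smooth bounded domain in $\R^3$. There are a $C^\infty$ function $f:\Omega\times\R^7\to\R^7$, bounded together with all its derivatives, and a number $\nu_0$, such that for every $\nu\ge\nu_0$ the system
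\begin{equation}\label{rd}
u_t=\nu\Delta u-u+f(x,u),
\end{equation}
with Neumann conditions on $\partial\Omega$, has a global attractor $\cA$ in $L^2(\Omega;\R^7)$ with these properties:
\begin{enumerate}
\item[\textit{1.}] $\cA$ lies in an inertial manifold of dimension seven; in particular $S(t)$ is a flow on $\cA$, and {\rm(i)--(iii)} hold with a Lipschitz $\mathcal F$;
\item[\textit{2.}] the flow on $\cA$ is not topologically equivalent to the flow on any stable set of any $C^\infty$ vector field on a finite-dimensional manifold;
\item[\textit{3.}] the map $S(1)|_{\cA}$ is not topologically conjugate to the restriction to a stable set of any $C^\infty$ diffeomorphism of a finite-dimensional manifold.
\end{enumerate}
\end{theorem}

Thus (i)--(iii) cannot in general be achieved with $\mathcal F$ as smooth as the original equation, whatever the dimension $M$ and however irregular the map $L$. The next result shows that the threshold is exact, and that the theorem of Kostianko and Zelik (2024) does not extend to $r=\infty$ even up to homeomorphism.

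\begin{corollary}\label{sphere}
If $\Omega$ is the round sphere $\mathbb S^3$ then, for the single equation \eqref{rd}, properties {\rm(i)--(iii)} can be achieved with $\mathcal F\in C^r$ for every finite $r$, but not with $\mathcal F\in C^\infty$.
\end{corollary}

The idea is to measure how much a system can remember. An eigenfunction of $-\Delta$ with eigenvalue $\lambda$ can store a real number, which decays at rate $1+\nu\lambda$ and can later be amplified and read. By Weyl's law about $\mu^{d/2}$ such registers decay at rate at most $\mu$. On an attractor of a smooth ODE, on the other hand, the same information would have to be carried by a short piece of an unstable curve. At the relevant precision this piece is a polynomial curve of degree $O(\mu)$, so it can hold only $O(\mu)$ numbers. For $d\ge3$ the two counts are incompatible.

The use of Yomdin's (1987) method to restrict the topological dynamics of $C^\infty$ maps is familiar from entropy theory (see Buzzi, 1997), and Harrison (1975) found diffeomorphisms that cannot be made smoother on their own manifold. Our counting argument is in the spirit of the lower bounds of Vitushkin (1954) and Warren (1968), and the idea of running programs on a horseshoe goes back to Moore (1991). To our knowledge the obstruction itself is new.

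\subsection*{Structure of the paper}
The proof of Theorem \ref{main} has four steps:
\begin{itemize}
\item the construction of \eqref{rd}, and a description of its memory in terms of the closeness of orbits (Section \ref{sec:eq}, Proposition \ref{memory}),
\item a bound on the number of nearly polynomial curves that a smooth map can tell apart (Section \ref{sec:count}, Proposition \ref{count}),
\item a proof that in any smooth model one particular segment of $\cA$ must become a smooth curve (Section \ref{sec:curve}, Proposition \ref{curve}), and
\item a comparison of the two counts (Section \ref{sec:proof}).
\end{itemize}

\section{Building an equation with a large memory}\label{sec:eq}

We normalise the measure on $\Omega$ to have total mass one, and write $\|\cdot\|$ for the $L^2$ norm and $\overline\phi$ for the mean of $\phi$. Let $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $-\Delta$, with real orthonormal eigenfunctions $e_k\in C^\infty(\Omega)$. The hypothesis $d\ge3$ is used only through Weyl's law, which gives
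\begin{equation}\label{weyl}
\lambda_m/m\longrightarrow0\qquad\text{as }m\to\infty .
\end{equation}
We also need the standard heat semigroup estimates
\begin{equation}\label{heat}
\|e^{t\Delta}\phi\|_\infty\le\|\phi\|_\infty,\qquad
\|e^{t\Delta}\phi-\overline\phi\|_\infty\le C_\Omega e^{-\lambda_1t}\|\phi\|_\infty .
\end{equation}

\subsection{The equation}
The unknown is $u=(z,\xi,\zeta,v,w)$. Here $z\in\mathbb C$ is a clock, $(\xi,\zeta)\in\R^2$ moves on a horseshoe that supplies instructions, $v=(v^1,v^2)\in\R^2$ holds the registers, and $w\in\R$ is an amplifier.

\smallskip\noindent\emph{The clock.} Choose a smooth $G_0:\mathbb C\to\mathbb C$ with $G_0(z)=(1-|z|^2+2\pi i)z$ for $|z|\le2$, $G_0(z)=-z$ for $|z|\ge3$, and ${\rm Re}(z^*G_0(z))<0$ for $|z|>1$, where $z^*$ is the complex conjugate. A bounded complete solution of $\dot z=G_0(z)$ either runs round the unit circle with period one or tends to $0$ as $t\to-\infty$. Choose nonnegative $\theta_1,\dots,\theta_4\in C_c^\infty(\mathbb C)$ such that $t\mapsto\theta_j(e^{2\pi it})$, $t\in[0,1]$, is supported in $(\frac{j-1}4,\frac j4)$ and has integral one. Along $z=e^{2\pi it}$ we write simply $\theta_j(t)$.

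\smallskip\noindent\emph{The horseshoe.} We use five symbols $0,1,\sW,\sR,\sA$, identified with $0,1,2,3,4$. The last three stand for write, read and amplify. For a symbol $j$ and a word $\omega=\omega_1\cdots\omega_n$ put
\[
\sigma_j(s)=\frac{s+2j+1}{11},\qquad
\sigma_\omega=\sigma_{\omega_1}\circ\cdots\circ\sigma_{\omega_n},\qquad
I_\omega=\sigma_\omega([0,1]).
\]
Distinct words of length $n$ give intervals of length $11^{-n}$ that are at least $11^{-n}$ apart. An infinite word $\omega$ determines a point $[\omega]=\bigcap_nI_{\omega_1\cdots\omega_n}$. Since $[\omega]\in\sigma_{\omega_1}([\frac1{11},\frac{10}{11}])$,
\begin{equation}\label{margin}
|\xi-[\omega]|<\rho:=\tfrac1{121}\quad\Longrightarrow\quad\xi\in I_{\omega_1}.
\end{equation}
Let $\iota\in C_c^\infty(\R)$ equal $2j+1$ on $[2j+1,2j+2]$ for $j=0,\dots,4$. Choose a smooth $G_1(z,\xi,\zeta)$ such that $G_1+(\xi,\zeta)$ has compact support in $(\xi,\zeta)$, is bounded with all its derivatives, and
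\[
G_1=\theta_2(z)(\log11)\,(\xi,-\zeta)+\theta_3(z)\big(0,\iota(\xi)/11\big)-\theta_4(z)\big(\iota(11\zeta),0\big)
\]
for $(\xi,\zeta)\in[-1,12]^2$. When $z=e^{2\pi it}$, a point of $I_j\times[0,1]$ moving under $G_1$ is at rest for $0\le t\le\frac14$, and is then stretched and sheared twice. The result at $t=1$ is
\begin{equation}\label{shoe}
(\xi,\zeta)\longmapsto(\sigma_j^{-1}\xi,\ \sigma_j\zeta).
\end{equation}
So $\xi$ encodes the symbols still to be executed, and $\zeta$ records those already executed, in reverse order.

\smallskip\noindent\emph{The instructions.} Let $\chi\in C_c^\infty((-\frac12,\frac32))$ equal $1$ on $[0,1]$, and put $\chi_\omega=\chi\circ\sigma_\omega^{-1}$. Then $\chi_\omega=1$ on $I_\omega$, and $\chi_\omega=0$ on $I_{\omega'}$ whenever neither of $\omega,\omega'$ is an initial segment of the other. For $k\ge1$ consider the words
\[
\sW_k=\sW1^k0,\qquad \sR_k=\sR1^k0,
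\]
where powers denote repetition. None of them is an initial segment of another. Choose $\varepsilon_k>0$ with $\sum_k\varepsilon_k\|e_k\|_\infty\le1$, decreasing so fast that
\[
a_{\sW}(x,\xi)=\sum_{k\ge1}\varepsilon_k\chi_{\sW_k}(\xi)e_k(x),\qquad
a_{\sR}(x,\xi)=\sum_{k\ge1}\varepsilon_k\chi_{\sR_k}(\xi)e_k(x)
\]
converge uniformly with all derivatives. Let $g\in C_c^\infty(\R)$ satisfy $g(s)=s$ for $|s|\le10$. Our system is
\begin{equation}\label{system}
\begin{aligned}
z_t&=\nu\Delta z+G_0(z),\\
(\xi,\zeta)_t&=\nu\Delta(\xi,\zeta)+G_1(z,\xi,\zeta),\\
v_t&=\nu\Delta v-v+\theta_1(z)\,a_{\sW}(x,\xi)\,\big(g(\zeta),1\big),\\
w_t&=\nu\Delta w-w+\theta_1(z)\Big(2\chi_{\sA}(\xi)g(w)+a_{\sR}(x,\xi)\big(g(v^1)-g(\zeta)g(v^2)\big)\Big).
\end{aligned}
\end{equation}
It has the form \eqref{rd}. Let $\kappa\ge1$ be a Lipschitz constant in $u$ for both $f$ and $-u+f$, put $\nu_0=3\kappa/\lambda_1$, and fix $\nu\ge\nu_0$.

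\begin{lemma}\label{basic}
The system \eqref{system} has a global attractor $\cA$, and item 1 of Theorem \ref{main} holds. On $\cA$ the components $z,\xi,\zeta$ do not depend on $x$.
\end{lemma}

\begin{proof}
Since $f$ is bounded and Lipschitz, there is a global attractor, and it consists of the values of the bounded complete solutions. The operator $1-\nu\Delta$ has a spectral gap of length $\nu\lambda_1>2\kappa$ above the seven-dimensional space of constants. By the spectral gap theorem (see Zelik, 2014), there is an inertial manifold that is a Lipschitz graph over this space. This gives item 1, with $Lu=\overline u$.

For the last claim we argue as in Conway et al.\ (1978). The vector $y=(z,\xi,\zeta)$ solves a closed system $y_t=\nu\Delta y+G(y)$. As $G(\overline y)$ is orthogonal to $y-\overline y$,
\[
\tfrac12\tfrac{\d}{\d t}\|y-\overline y\|^2\le-(\nu\lambda_1-\kappa)\|y-\overline y\|^2 .
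\]
Hence $y=\overline y$ along every bounded complete solution.
\end{proof}

Let
\[
K=\{u\in\cA:\ z=1\},\qquad T=S(1)|_K .
\]
Then $T$ is a homeomorphism of the compact set $K$, whose points we write as $(\xi,\zeta,v,w)$. We call one application of $T$ a \emph{step}. If $(\xi,\zeta)\in I_j\times[0,1]$ with $j\in\{0,1\}$, then during the step $v$ and $w$ solve $\phi_t=\nu\Delta\phi-\phi$.

Let $\mathcal C=\{[\omega]:\omega\in\{0,1\}^{\mathbb N}\}$, and for $\zeta\in\mathcal C$ consider the segment
\[
\Gamma_\zeta=\{(\xi,\zeta,0,0):\ \xi\in[0,1]\}.
\]
If $\zeta=\sigma_j\zeta'$ with $j\in\{0,1\}$ and $\zeta'\in\mathcal C$, then $(\xi,\zeta,0,0)$ is the image of $(\sigma_j\xi,\zeta',0,0)$. So every point of $\Gamma_\zeta$ has a bounded backward orbit, and $\Gamma_\zeta\subset K$. The set
\[
K_0=\{(\xi,\zeta,0,0):\ \xi,\zeta\in\mathcal C\}
\]
is invariant, and $T|_{K_0}$ is conjugate to the full shift on two symbols.

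\begin{lemma}\label{leaf}
Let $u_0=(\xi_0,\zeta_0,0,0)\in K_0$ and $u\in K$. If $\|T^{-j}u-T^{-j}u_0\|<\rho$ for all $j\ge0$, then $u\in\Gamma_{\zeta_0}$.
\end{lemma}

\begin{proof}
By \eqref{margin}, for each $j\ge0$ the $(\xi,\zeta)$ components of $T^{-j}u$ and $T^{-j}u_0$ lie in the same rectangle $I_0\times[0,1]$ or $I_1\times[0,1]$. Each step from $T^{-j}u$ to $u$ therefore multiplies $\|v\|$, $\|w\|$ and the difference of the $\zeta$ components by at most $e^{-1}$. These quantities are bounded along the backward orbit, so they vanish.
\end{proof}

\subsection{Storing and retrieving information}
Fix a number $m\ge1$ of registers, and put
\[
\mu_k=1+\nu\lambda_k,\qquad\mu=\lceil\mu_m\rceil .
\]
Each register will hold $b$ binary digits. To the data $p=(p_1,\dots,p_m)$, with $p_k\in\{0,1\}^b$, we associate the word
\[
U_p=0^bp_1\sW_1\ 0^bp_2\sW_2\ \cdots\ 0^bp_m\sW_m\ 0^b .
\]
Its length $n_0$ does not depend on $p$, and $n_0\le(2m+2)b$ when $b$ is large. Given $\zeta_*\in\mathcal C$ and a word $\beta\in\{0,1\}^\ell$, define the arc
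\[
\Gamma_{p,\beta}=T^{n_0}\{(\xi,\zeta_*,0,0):\ \xi\in I_{U_p\beta}\}\subset K .
\]
Its points have just stored $p$ and are about to wait while $\beta$ is executed. Write $d_n(u,u')=\max_{0\le j\le n}\|T^ju-T^ju'\|$.

\begin{proposition}\label{memory}
For each $m$ there are $b_0$ and $C$ with the following property. Let $b\ge b_0$, $\ell\ge(2m+4)b$, $n=4\mu\ell$, $\zeta_*\in\mathcal C$ and $\beta\in\{0,1\}^\ell$. Then there are points $q_{k,c}\in K$, for $1\le k\le m$ and $c\in\{0,1\}^b$, such that for all data $p$:
\begin{itemize}
\item[(a)] if $p_k=c$, then $d_n(u,q_{k,c})\le Ce^{-b}$ for some $u\in\Gamma_{p,\beta}$;
\item[(b)] if $p_k\ne c$, then $d_n(u,q_{k,c})\ge\rho$ for every $u\in\Gamma_{p,\beta}$.
\end{itemize}
\end{proposition}

\begin{proof}
Constants in this proof may depend on $m$ and on the equation, but on nothing else. For an integer $N_k$ to be chosen below, put
\[
V=\beta\,0^bc\,\sR_k\,\sA^{N_k},\qquad q_{k,c}=\big([V0^\infty],[0^\infty],0,0\big).
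\]
Since $V0^\infty$ contains no $\sW$, we have $v=w=0$ along the forward orbit of $q_{k,c}$. We now follow a point $(\xi,\zeta_*,0,0)$ with $\xi\in I_{U_pV}$ while it executes $U_pV$. Recall that $(\xi,\zeta)$ is at rest whenever $\theta_1\ne0$.

\smallskip\noindent\emph{Writing.} The source term in the equation for $v$ vanishes except during the $m$ steps that execute a symbol $\sW$. The step at the start of $\sW_i$ adds to $v$ the function
\[
\varepsilon_i\alpha_i\,(\zeta_i,1)\,e_i,\qquad
\alpha_i=\int_0^1e^{-\mu_i(1-t)}\theta_1(t)\,\d t\in(0,1),
\]
which thereafter decays at rate $\mu_i$. Here $\zeta_i$ is the value of $\zeta$ at the start of that step. By \eqref{shoe} it lies in $I_{\tilde p_i0^b}$, where the tilde reverses a word. Since $U_p$ ends with $0^b$, from time $n_0$ onwards
\begin{equation}\label{vsmall}
\|v^1\|_\infty,\ \|v^2\|_\infty\le e^{-b}.
\end{equation}

\smallskip\noindent\emph{Reading.} We have $w=0$ until $\sR_k$ is reached. At that moment $\zeta$ has a value $\zeta'\in I_{\tilde c0^b}$, so
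\begin{equation}\label{gap}
|\zeta_k-\zeta'|\le11^{-2b}\ \text{ if }p_k=c,\qquad
|\zeta_k-\zeta'|\ge11^{-b}\ \text{ if }p_k\ne c .
\end{equation}
During the next step
\[
w_t=\nu\Delta w-w+\theta_1\varepsilon_ke_k\,(v^1-\zeta'v^2).
\]
Let $t_k$ be the number of steps strictly between the step that wrote register $k$ and this one. It does not depend on $p$, $c$ or $\beta$, and $t_k\le n_0+\ell+2b\le2\ell$. By orthonormality, at time $t\in[0,1]$ into the step the mean of $e_k(v^1-\zeta'v^2)$ is exactly
\[
\varepsilon_k\alpha_ke^{-\mu_k(t_k+t)}(\zeta_k-\zeta').
\]
Let $w_0$ be the value of $w$ once all $k+2$ symbols of $\sR_k$ have been executed. Integrating the equation for the mean, and using \eqref{heat} and \eqref{vsmall}, we get
\[
\overline{w_0}=\gamma_k(\zeta_k-\zeta'),\qquad\|w_0\|_\infty\le2e^{-b},
\]
where
\[
\gamma_k=\varepsilon_k^2\,\alpha_k\,e^{-\mu_kt_k-k-1}\int_0^1e^{-(1-t)}\theta_1(t)e^{-\mu_kt}\,\d t .
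\]
The bound $\|w\|_\infty\le2e^{-b}$ also holds at all earlier times. Note that $0<\gamma_k<1$ and $\log(1/\gamma_k)\le2\mu\ell+C$. Define $N_k\ge1$ by
\begin{equation}\label{Nk}
1\le e^{N_k}\gamma_k11^{-b}<e .
\end{equation}
For large $b$ the length of $V$ is then at most $\ell+2\mu\ell+5b\le n$.

\smallskip\noindent\emph{Amplifying.} Measure time $t\in[0,N_k]$ from the start of the block $\sA^{N_k}$. As long as $\|w\|_\infty\le10$, the function $w$ coincides with the solution
\[
\hat w(t)=\exp\Big(\int_0^t(2\theta_1-1)\Big)\,e^{\nu t\Delta}w_0
\]
of the corresponding linear equation. The exponential factor equals $e^j$ at an integer time $j$, and is at most $e^{j+2}$ on $[j,j+1]$. As $\nu\lambda_1\ge1$, \eqref{heat} shows that $\hat w(t)$ differs from its mean by at most $Ce^{-b}$ in $L^\infty$. The mean at time $j$ is
\[
\omega_j=e^j\gamma_k(\zeta_k-\zeta').
\]
If $|\omega_j|<1$ and $b$ is large, then $\|\hat w\|_\infty\le e^2+Ce^{-b}<10$ on $[j,j+1]$. Hence $w=\hat w$ up to and including the first integer time $j$ with $|\omega_j|\ge1$, or up to time $N_k$ if there is no such time.

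\smallskip
To prove (a), let $u=T^{n_0}([U_pV0^\infty],\zeta_*,0,0)\in\Gamma_{p,\beta}$. The points $u$ and $q_{k,c}$ have the same $\xi$ component. Their $\zeta$ components both lie in $I_{0^b}$, and the difference contracts under $T$. By \eqref{gap} and \eqref{Nk}, $|\omega_j|\le e\cdot11^{-b}$ for $j\le N_k$. So $\|w\|_\infty\le Ce^{-b}$ at all integer times to the end of $V$, after which $w$ decays. Together with \eqref{vsmall} this gives (a).

To prove (b), suppose that $u\in\Gamma_{p,\beta}$ and $d_n(u,q_{k,c})<\rho$. By \eqref{margin} and \eqref{shoe}, $u$ executes the same first $n$ symbols as $q_{k,c}$. So $u=T^{n_0}(\xi,\zeta_*,0,0)$ with $\xi\in I_{U_pV}$, and the computation above applies. By \eqref{gap} and \eqref{Nk}, $|\omega_{N_k}|\ge1$. Hence $|\overline w|\ge1$ at $T^ju$ for some $j\le n$, whereas $w=0$ at $T^jq_{k,c}$. This is a contradiction.
\end{proof}

\section{Limiting the memory of a smooth map}\label{sec:count}

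In this section $P:\R^M\to\R^M$ is a $C^\infty$ map all of whose derivatives are bounded, and $\Lambda\ge1$ is an integer such that $e^\Lambda$ is a Lipschitz constant for $P$. We write
\[
B_n(y,\delta)=\{y':\ |P^jy'-P^jy|\le\delta\ \text{ for }0\le j\le n\}.
\]

A subset of $\R^D$ has \emph{complexity at most $E$} if it is a Boolean combination of at most $E$ sets $\{\Pi>0\}$, where each $\Pi$ is a polynomial of degree at most $E$. We use three facts from real algebraic geometry.
\begin{itemize}
\item[(A)] A coordinate projection of such a set has complexity bounded in terms of $D$ and $E$ (Tarski--Seidenberg; see Bochnak et al., 1998).
\item[(B)] Any $N\ge1$ polynomials of degree at most $E$ on $\R^D$ realise at most $C(D,E)N^D$ sign patterns in $\{-,0,+\}^N$ (Warren, 1968; Pollack and Roy, 1993).
\item[(C)] If $Y\subset[0,1]^D$ has complexity at most $E$ and dimension at most $M$, then for each $r$ it is the union of the images of at most $C(D,E,r)$ maps $(0,1)^M\to Y$ of class $C^r$, whose partial derivatives of order up to $r$ are bounded by $C(D,E,r)$ (the Yomdin--Gromov lemma; see Gromov, 1987, and Binyamini and Novikov, 2021).
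\end{itemize}

The next lemma says that a small dynamical ball is, up to a change of radius, a union of few simple sets. The induction in its proof is that of Yomdin (1987) and Gromov (1987); we include it because we need a semialgebraic conclusion.

\begin{lemma}\label{yomdin}
For all $\epsilon,\eta>0$ there are $\delta>0$, $E$ and $C$ such that, for every $y\in\R^M$ and $n\ge0$, some union $Y$ of at most $Ce^{\epsilon n}$ sets of complexity at most $E$ satisfies
\[
B_n(y,\delta)\subset Y\subset B_n(y,\eta).
\]
\end{lemma}

\begin{proof}
Fix an integer $r\ge2$ with $r\ge4M\Lambda/\epsilon$. The constants $C_0,C_1,\dots\ge1$ depend only on $M$ and $r$. Let $Q=(0,1)^M$ and $\|\psi\|_r=\max_{1\le i\le r}\sup\|D^i\psi\|$. For $s\le1$ the cube $Q$ is a union of at most $(3/s)^M$ open cubes of side $s$. To \emph{subdivide} a map $\psi$ on $Q$ with ratio $s$ means to replace it by its compositions with the homotheties of $Q$ onto these cubes. This multiplies derivatives of order $i$ by $s^i$.

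Let $J$ be an integer to be chosen, and put $\Theta=e^{\Lambda J}$, $y_i=P^{iJ}y$ and
\[
F_i(\upsilon)=\delta^{-1}\big(P^J(y_i+\delta\upsilon)-y_{i+1}\big).
\]
If $\delta$ is small, depending on $J$ and $r$ but not on $y$, then $\|F_i\|_r\le\Theta$. Put $H_0={\rm id}$, $H_{i+1}=F_i\circ H_i$ and
\[
Z_i=\{\upsilon:\ |H_j(\upsilon)|\le1\ \text{ for }0\le j\le i\}.
\]

\smallskip\noindent\emph{Claim.} The set $Z_i$ is covered by the images of at most $(C_1\Theta^{M/r})^{i+1}$ maps $\psi:Q\to\R^M$ of class $C^r$ such that $\|H_j\circ\psi\|_r\le1$ for $0\le j\le i$.

\smallskip
For $i=0$ use translations. Let $\psi$ be one of the maps for $Z_i$. By the chain rule $\|H_{i+1}\circ\psi\|_r\le C_0\Theta$. After subdividing with ratio $(C_0\Theta)^{-1/r}$, we may assume in addition that $\|D^r(H_{i+1}\circ\psi)\|\le1$. Let $\Pi$ be the Taylor polynomial of degree $r-1$ of $H_{i+1}\circ\psi$ at the centre of $Q$. Then $H_{i+1}\circ\psi-\Pi$ and its derivatives of order up to $r$ are bounded by $C_2$. In particular $\psi^{-1}(Z_{i+1})$ lies in $Q'=Q\cap\{|\Pi|\le C_2+1\}$.

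Apply (C) to the graph of $\Pi$ over $Q'$, rescaled into a unit cube. This covers $Q'$ by the images of at most $C_3$ maps $\phi:Q\to Q$ with $\|\phi\|_r\le C_3$ and $\|\Pi\circ\phi\|_r\le C_3$. Consequently $\|H_j\circ\psi\circ\phi\|_r\le C_4$ for all $j\le i+1$. One more subdivision, with ratio $1/C_4$, proves the claim.

\smallskip
Choose $J$ so that $C_1\le e^{\epsilon J/4}$; by the choice of $r$ we also have $\Theta^{M/r}\le e^{\epsilon J/4}$. Apply the claim with $i=\lfloor n/J\rfloor$, and discard the maps whose images miss $Z_i$. There remain at most $e^{\epsilon(n+J)/2}$ maps, and they satisfy $|H_j\circ\psi|\le1+\sqrt M$ for $j\le i$. So the sets $y+\delta\psi(Q)$ cover $B_n(y,\delta)$ and lie in $B_n(y,(1+\sqrt M)\Theta\delta)$.

Finally subdivide with ratio $s=e^{-\epsilon n/(2M)}$. This leaves at most $Ce^{\epsilon n}$ maps $\psi$. Each differs from its own Taylor polynomial $\Pi_\psi$ of degree $r-1$ by at most $C_2s^r\le C_2e^{-\Lambda n}$. By (A), the set
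\[
\{y+\delta\upsilon:\ |\upsilon-\Pi_\psi(\upsilon')|\le C_2e^{-\Lambda n}\ \text{ for some }\upsilon'\in Q\}
\]
has complexity bounded in terms of $M$ and $r$. It contains $y+\delta\psi(Q)$ and lies within $2C_2\delta e^{-\Lambda n}$ of that set, so it is contained in $B_n(y,C_5\Theta\delta)$. It remains to take $\delta$ so small that $C_5\Theta\delta\le\eta$.
\end{proof}

By a \emph{polynomial curve of degree less than $r$} we mean the image of $[0,1]$ under a polynomial map into $\R^M$ of degree less than $r$. It is specified by $Mr$ coefficients.

\begin{proposition}\label{count}
For all $\epsilon,\eta>0$ and $r\ge1$ there are $\delta>0$ and $C$ with the following property. Let $n\ge0$ and $y_1,\dots,y_N\in\R^M$. Let $(X_p)_{p\in\mathcal P}$ be compact sets, each within Hausdorff distance $\delta e^{-\Lambda n}$ of a polynomial curve of degree less than $r$. Suppose that whenever $p\ne p'$ there is an $i$ such that $X_p$ meets $B_n(y_i,\delta)$ and $X_{p'}$ misses $B_n(y_i,\eta)$. Then
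\[
\#\mathcal P\le C\big(Ne^{\epsilon n}\big)^{Mr}.
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{yomdin} with $\epsilon$ and $\eta/2$. It gives $\delta_1>0$ and sets $Y_i$ with $B_n(y_i,\delta_1)\subset Y_i\subset B_n(y_i,\eta/2)$. Put $\delta=\frac12\min(\delta_1,\eta)$, and let $a_p\in\R^{Mr}$ be the coefficient vector of the curve that approximates $X_p$.

Points at distance at most $\delta e^{-\Lambda n}$ stay within $\delta$ of each other for $n$ iterates. So the curve with coefficients $a_p$ meets $Y_i$ if $X_p$ meets $B_n(y_i,\delta)$, and misses $Y_i$ if $X_p$ misses $B_n(y_i,\eta)$.

By (A), the coefficient vectors whose curve meets one given piece of one $Y_i$ form a set of bounded complexity. All these sets together are defined by at most $CNe^{\epsilon n}$ polynomials of bounded degree on $\R^{Mr}$. The signs of these polynomials at $a_p$ determine which of the $Y_i$ the curve meets, so distinct $p$ give distinct sign patterns. Now use (B).
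\end{proof}

\section{Finding a smooth curve in the attractor}\label{sec:curve}

A homeomorphism could take the segments $\Gamma_\zeta$ to very wild arcs. In this section we show that, if the image of $\cA$ is stable for a smooth system, at least one of these arcs is smooth. The reason is that a stable set $X$ contains every point whose backward orbit accumulates on $X$, and therefore contains unstable manifolds. We first reduce items 2 and 3 of Theorem \ref{main} to a common setting.

\begin{lemma}\label{section}
Suppose that item 2 or item 3 of Theorem \ref{main} fails. Then there are a manifold $\Sigma$, a topological embedding $h:K\to\Sigma$, and a $C^\infty$ diffeomorphism $P$ between two open neighbourhoods of $h(K)$ in $\Sigma$, such that $P\circ h=h\circ T$ and
\begin{itemize}
\item[(U)] every point of $\Sigma$ whose backward orbit is defined and converges to the set $h(K)$ belongs to $h(K)$.
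\end{itemize}
\end{lemma}

\begin{proof}
Let $\cA_1=\{u\in\cA:|z|=1\}$. By the properties of the clock, a point of $\cA$ whose backward orbit accumulates on $\cA_1$ lies in $\cA_1$.

Suppose first that $h_0:\cA\to X$ conjugates $S(1)$ to a diffeomorphism $P$ on a stable set $X$, and put $h=h_0|_K$. A point as in (U) lies in $X$, so it equals $h_0(u)$ with $u\in\cA$. The clock component of $S(-j)u$ tends to $1$. Hence $u\in\cA_1$, this component is independent of $j$, and $u\in K$.

Now suppose that $h_0:\cA\to X$ is a topological equivalence with a smooth flow $\varphi$ on a stable set $X$. We construct a smooth cross-section by averaging, as in Schwartzman (1957). Put $X_1=h_0(\cA_1)$, and let $Z:X_1\to\mathbb S^1$ be the clock component of $h_0^{-1}$. Along each orbit in $X_1$ the argument of $Z$ increases strictly from $-\infty$ to $+\infty$. By compactness its increment over unit time is at least some $c>0$.

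Choose a smooth circle-valued function $Z_1$ near $X_1$ whose argument differs from that of $Z$ by less than $\min(c/3,1)$ on $X_1$. Let $\Delta_s(y)$ be the increment of $\arg Z_1$ along the orbit of $y$ over the time interval $[0,s]$, and put
\[
Z_2(y)=Z_1(y)\exp\Big(i\int_0^1\Delta_s(y)\,\d s\Big).
\]
This function is smooth near $X_1$. On $X_1$ the derivative of its argument along the flow is $\Delta_1\ge c/3$, and $Z_2=Ze^{2\pi i\psi}$ for a continuous real function $\psi$. So, near $X_1$, the set $\Sigma=\{Z_2=1\}$ is a smooth hypersurface transverse to the flow. Following the flow until $\arg Z_2$ has increased by $2\pi$ defines a smooth diffeomorphism $P$ between neighbourhoods of $Y=\Sigma\cap X_1$ in $\Sigma$.

Consider the continuous map
\[
Y\longrightarrow K,\qquad y\longmapsto S(\psi(y))\,h_0^{-1}(y).
\]
Let $u(t)$ be an orbit in $\cA_1$, parametrised so that its clock is $e^{2\pi it}$. The function $t+\psi(h_0u(t))$ is a lift of $\arg Z_2/2\pi$, so it is an increasing homeomorphism of $\R$. The points of $Y$ on the image orbit are those where this function takes an integer value $j$, and our map sends such a point to $u(j)$. It is therefore a bijection conjugating $P|_Y$ to $T$. Let $h$ be its inverse.

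A point as in (U) has a backward $\varphi$-orbit that accumulates on $X_1$. So it lies in $X$, hence in $X_1$, hence in $Y=h(K)$.
\end{proof}

We need the following combination of Ruelle's (1978) entropy inequality, which provides a positive Lyapunov exponent, and the unstable manifold theorem of Pesin (1976) and Ruelle (1979). Both results involve only the germ of the map along the support of the measure.

\begin{theorem}[Pesin, Ruelle]\label{pesin}
Let $P$ be a $C^\infty$ diffeomorphism between open subsets of a manifold, preserving a compactly supported ergodic probability measure of positive entropy. Then almost every point is the centre of a $C^\infty$ embedded disc $\mathcal W$, of dimension at least one, on which all the maps $P^{-j}$ are defined and for which ${\rm diam}\,P^{-j}\mathcal W\to0$ as $j\to\infty$.
\end{theorem}

\begin{proposition}\label{curve}
Suppose that item 2 or item 3 of Theorem \ref{main} fails. Then there are a compactly supported $C^\infty$ map $P:\R^M\to\R^M$, a topological embedding $h:K\to\R^M$ with $P\circ h=h\circ T$, a point $\zeta_*\in\mathcal C$, and an injective $C^\infty$ path $\gamma:[0,1]\to\R^M$ with image $h(\Gamma_{\zeta_*})$.
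\end{proposition}

\begin{proof}
Take $\Sigma$, $P$ and $h$ from Lemma \ref{section}. Transport the $(\frac12,\frac12)$ Bernoulli measure on $K_0$ to $h(K_0)$; its entropy is $\log2$. Theorem \ref{pesin} gives $u_0=(\xi_0,\zeta_0,0,0)\in K_0$ and a smooth embedded path $c:[-1,1]\to\Sigma$, with $c(0)=h(u_0)$, whose backward iterates have diameter tending to zero. By (U) the path lies in $h(K)$.

Since $h^{-1}$ is uniformly continuous, after replacing $c$ and $u_0$ by suitable backward iterates we may assume that
\[
\|T^{-j}h^{-1}c(s)-T^{-j}u_0\|<\rho\qquad\text{for all }s\text{ and all }j\ge0 .
\]
By Lemma \ref{leaf}, $h^{-1}\circ c$ is an injective path in the segment $\Gamma_{\zeta_0}$. Its $\xi$ component is thus strictly monotone, and covers a neighbourhood of $\xi_0\in\mathcal C$. This neighbourhood contains $I_\omega$ for some $j$ and some $\omega\in\{0,1\}^j$.

The map $T^j$ takes the part of $\Gamma_{\zeta_0}$ over $I_\omega$ homeomorphically onto $\Gamma_{\zeta_*}$, where $\zeta_*=\sigma_{\tilde\omega}\zeta_0\in\mathcal C$. Let $\gamma$ be the restriction of $P^j\circ c$ to the corresponding interval, reparametrised affinely. Finally embed $\Sigma$ in some $\R^M$. Using a tubular neighbourhood and a cut-off function, extend $P$ from a neighbourhood of $h(K)$ in $\Sigma$ to a compactly supported smooth map of $\R^M$.
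\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

One point remains before the two counts can be compared. We know nothing about the way $\gamma$ parametrises the symbols, so the image of a given arc $\Gamma_{p,\beta}$ need not be exponentially short. This is the purpose of the waiting word $\beta$: there are so many choices that most of them give short arcs.

\begin{proof}[Proof of Theorem \ref{main}]
Item 1 is contained in Lemma \ref{basic}. Suppose that item 2 or item 3 fails, and take $P$, $h$, $\zeta_*$ and $\gamma$ from Proposition \ref{curve}. Let $\Lambda\ge1$ be an integer such that $e^\Lambda$ is a Lipschitz constant for $P$. By compactness there is an $\eta>0$ such that, for $u,u'\in K$,
\begin{equation}\label{eta}
\|u-u'\|\ge\rho\quad\Longrightarrow\quad|h(u)-h(u')|>\eta .
\end{equation}

(1) \emph{Choice of constants.} By \eqref{weyl} we can fix $m$ so large that
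\begin{equation}\label{choice}
m>2Mr,\qquad\text{where }r=13\Lambda\mu\ \text{ and }\ \mu=\lceil1+\nu\lambda_m\rceil .
\end{equation}
For a large integer $b$ put
\[
\ell=8\Lambda(m+1)b,\qquad n=4\mu\ell .
\]
Then $\ell\ge(2m+4)b$ and $\ell\ge4\Lambda n_0$. Define $\epsilon>0$ by $e^{\epsilon n}=2^b$; it does not depend on $b$. Let $\delta$ be given by Proposition \ref{count} for these $\epsilon$, $\eta$ and $r$. From now on only $b$ varies, and constants $C$ do not depend on it.

\smallskip
(2) \emph{Choice of the waiting word.} The $\xi$ component of $h^{-1}\circ\gamma$ is a homeomorphism of $[0,1]$. Let $J_{p,\beta}$ be the preimage of $I_{U_p\beta}$ under it. This is a closed interval, and
\[
h(\Gamma_{p,\beta})=P^{n_0}\gamma(J_{p,\beta}).
\]
For fixed $p$ the $2^\ell$ intervals $J_{p,\beta}$ are disjoint, so at least half of them have length at most $2^{1-\ell}$. By averaging, there is a single $\beta\in\{0,1\}^\ell$ for which the set
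\[
\mathcal P=\{p:\ |J_{p,\beta}|\le2^{1-\ell}\}
\]
contains at least half of all the data. Thus $\#\mathcal P\ge2^{mb-1}$. Fix this $\beta$ and put $X_p=h(\Gamma_{p,\beta})$.

\smallskip
(3) \emph{The arcs are nearly polynomial.} We have
\[
\sup|(P^j\circ\gamma)^{(i)}|\le Ce^{i\Lambda j}\qquad\text{for }1\le i\le r,\ j\ge0 .
\]
This is clear for $i=1$. For $i\ge2$ it follows by induction on $i$: the chain rule bounds the left-hand side at $j+1$ by $e^\Lambda$ times its value at $j$, plus $Ce^{i\Lambda j}$. By Taylor's theorem, for $p\in\mathcal P$ the arc $X_p$ is within Hausdorff distance
\[
C\big(e^{\Lambda n_0}2^{-\ell}\big)^r\le C\big(e^{\ell/4}2^{-\ell}\big)^r\le Ce^{-r\ell/3}=Ce^{-\Lambda\mu\ell/3}e^{-\Lambda n}
\]
of a polynomial curve of degree less than $r$. For large $b$ this is at most $\delta e^{-\Lambda n}$.

\smallskip
(4) \emph{The arcs can be told apart.} Take the $N=m2^b$ points $h(q_{k,c})$, with $q_{k,c}$ from Proposition \ref{memory}. Let $p\ne p'$, choose $k$ with $p_k\ne p'_k$, and put $c=p_k$. By Proposition \ref{memory}(a) and the uniform continuity of $h$, the arc $X_p$ meets $B_n(h(q_{k,c}),\delta)$ once $b$ is large. By Proposition \ref{memory}(b) and \eqref{eta}, the arc $X_{p'}$ misses $B_n(h(q_{k,c}),\eta)$.

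\smallskip
Proposition \ref{count} now gives, for all large $b$,
\[
2^{mb-1}\le\#\mathcal P\le C\big(m2^b\cdot2^b\big)^{Mr}.
\]
Letting $b\to\infty$ we obtain $m\le2Mr$, which contradicts \eqref{choice}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sphere}]
The negative statement is item 2 of Theorem \ref{main}. For the positive one we use Theorem 1.1 of Kostianko and Zelik (2024). It concerns equations $u_t+Au=F(u)$ on a Hilbert space $H$, where $A$ is positive and self-adjoint with compact inverse, the gaps between consecutive eigenvalues of $A$ are unbounded, and $F:H\to H$ is smooth and bounded with all its derivatives. For each finite $r$ it provides a finite-rank spectral projection $L$ and a dissipative $C^r$ equation on its range. This equation contains a copy under $L$ of an inertial manifold, with its dynamics, as a globally exponentially attracting invariant manifold. In particular (i)--(iii) hold.

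The eigenvalues of $-\Delta$ on $\mathbb S^3$ are $j(j+2)$, so $A=1-\nu\Delta$ has unbounded gaps. Take $H=H^2(\mathbb S^3;\R^7)$ and
\[
F(u)=\vartheta(\|u\|_H^2)\,f(\cdot,u),
\]
where $\vartheta\in C_c^\infty(\R;[0,1])$ equals one on $[0,R]$. Since $H^2(\mathbb S^3)$ is an algebra embedded in $C(\mathbb S^3)$, the map $F$ has the required smoothness.

Consider a bounded complete solution of this equation or of \eqref{rd}. Its nonlinear term is bounded in $L^2$, so the solution is bounded in $H^1$. The nonlinear term is then bounded in $H^1$, so the solution is bounded in $H^2$. None of these bounds depends on $R$. For large $R$ the two equations therefore have the same attractor, with the same dynamics.
\end{proof}

\section{Conclusion}

We have shown that the dynamics on the attractor of a smooth reaction--diffusion system in three space dimensions need not occur on any attractor of a smooth finite-dimensional system, even up to homeomorphism and a change of time. The cause is not a lack of spectral gaps. All the high modes in our example are slaved to seven variables, and yet their number leaves a trace in the topological dynamics.

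The phenomenon can be triggered by a very small perturbation. If all the $\varepsilon_k$ in \eqref{system} are set to zero, then $f$ does not depend on $x$, and the argument of Lemma \ref{basic} shows that $\cA$ is the attractor of the smooth equation $\dot u=-u+f(u)$ in $\R^7$. Since the $\varepsilon_k$ may be taken as small as we please, a spatial inhomogeneity that is arbitrarily small in $C^\infty$ can destroy every smooth model.

Several questions remain. Our argument uses the stability of the model set, so it does not exclude an embedding as an unstable invariant set. It needs \eqref{weyl}, and so says nothing about smooth domains in dimensions one and two. The nonlinearity is specially constructed, and it would be interesting to find an analytic or polynomial example. Finally, Corollary \ref{sphere} shows that an obstruction to $C^1$ models, if there is one, must come from a different mechanism.

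\section*{References}
\begingroup\small\parindent=0pt\parskip=2pt

G. Binyamini and D. Novikov (2021), The Yomdin--Gromov algebraic lemma revisited, \emph{Arnold Math. J.} 7, 419--430.

J. Bochnak, M. Coste and M.-F. Roy (1998), \emph{Real Algebraic Geometry}, Springer.

J. Buzzi (1997), Intrinsic ergodicity of smooth interval maps, \emph{Israel J. Math.} 100, 125--161.

S.-N. Chow, K. Lu and G. R. Sell (1992), Smoothness of inertial manifolds, \emph{J. Math. Anal. Appl.} 169, 283--312.

E. Conway, D. Hoff and J. Smoller (1978), Large time behavior of solutions of systems of nonlinear reaction-diffusion equations, \emph{SIAM J. Appl. Math.} 35, 1--16.

A. Eden, C. Foias, B. Nicolaenko and R. Temam (1994), \emph{Exponential Attractors for Dissipative Evolution Equations}, Wiley.

A. Eden, V. Kalantarov and S. Zelik (2013), Counterexamples to regularity of Ma\~n\'e projections in the theory of attractors, \emph{Russian Math. Surveys} 68, 199--226.

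C. Foias, G. R. Sell and R. Temam (1988), Inertial manifolds for nonlinear evolutionary equations, \emph{J. Differential Equations} 73, 309--353.

M. Gromov (1987), Entropy, homology and semialgebraic geometry, \emph{Ast\'erisque} 145--146, 225--240.

J. Harrison (1975), Unsmoothable diffeomorphisms, \emph{Ann. of Math.} 102, 85--94.

A. Kostianko and S. Zelik (2018), Inertial manifolds for 1D reaction-diffusion-advection systems. Part II: periodic boundary conditions, \emph{Commun. Pure Appl. Anal.} 17, 285--317.

A. Kostianko and S. Zelik (2024), Smooth extensions for inertial manifolds of semilinear parabolic equations, \emph{Anal. PDE} 17, 499--533; arXiv:2102.03473.

J. Mallet-Paret, G. R. Sell and Z. Shao (1993), Obstructions to the existence of normally hyperbolic inertial manifolds, \emph{Indiana Univ. Math. J.} 42, 1027--1055.

C. Moore (1991), Generalized shifts: unpredictability and undecidability in dynamical systems, \emph{Nonlinearity} 4, 199--230.

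Ya. B. Pesin (1976), Families of invariant manifolds corresponding to nonzero characteristic exponents, \emph{Math. USSR Izv.} 10, 1261--1305.

E. Pinto de Moura, J. C. Robinson and J. J. S\'anchez-Gabites (2011), Embedding of global attractors and their dynamics, \emph{Proc. Amer. Math. Soc.} 139, 3497--3512.

R. Pollack and M.-F. Roy (1993), On the number of cells defined by a set of polynomials, \emph{C. R. Acad. Sci. Paris} 316, 573--577.

J. C. Robinson (1999), Global attractors: topology and finite-dimensional dynamics, \emph{J. Dynam. Differential Equations} 11, 557--581.

J. C. Robinson and J. J. S\'anchez-Gabites (2016), On finite-dimensional global attractors of homeomorphisms, \emph{Bull. London Math. Soc.} 48, 483--498.

A. V. Romanov (2000), Three counterexamples in the theory of inertial manifolds, \emph{Math. Notes} 68, 378--385.

D. Ruelle (1978), An inequality for the entropy of differentiable maps, \emph{Bol. Soc. Brasil. Mat.} 9, 83--87.

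D. Ruelle (1979), Ergodic theory of differentiable dynamical systems, \emph{Publ. Math. IH\'ES} 50, 27--58.

S. Schwartzman (1957), Asymptotic cycles, \emph{Ann. of Math.} 66, 270--284.

A. G. Vitushkin (1954), On Hilbert's thirteenth problem, \emph{Dokl. Akad. Nauk SSSR} 95, 701--704.

H. E. Warren (1968), Lower bounds for approximation by nonlinear manifolds, \emph{Trans. Amer. Math. Soc.} 133, 167--178.

Y. Yomdin (1987), Volume growth and entropy, \emph{Israel J. Math.} 57, 285--300.

S. Zelik (2014), Inertial manifolds and finite-dimensional reduction for dissipative PDEs, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 144, 1245--1327.

\endgroup

\end{document}
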